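# Nonlinear Radiative Stability of a Gas Bubble in a Compressible Liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a gas bubble in an unbounded, inviscid, compressible liquid with surface tension, governed by the full free boundary Euler equations. The initial state is a smooth, localized, irrotational perturbation of size $\delta$ of the spherical equilibrium. No symmetry is assumed. We prove that the solution exists for a time at least $e^{c/\delta}$, during which the bubble sheds its oscillations as sound and approaches a steadily translating, slightly oblate bubble. If the equation of state is linearly degenerate at the equilibrium density, the solution is global and converges to a translating bubble. For every other equation of state there are data of size $\delta$ whose solution breaks down by time $e^{C/\delta}$. The main linear ingredient is a decay estimate about a translating bubble, where separation of variables is unavailable.

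## 1. Introduction

A spherical gas bubble can sit at rest in an unbounded, inviscid, compressible liquid with surface tension. When disturbed, it oscillates and emits sound. Energy is conserved, so the escape of sound to infinity is the only damping. We prove that this mechanism stabilizes the bubble for the nonlinear equations, and we identify the state to which it relaxes.

**Background.** Shapiro and Weinstein [18] linearized the problem at the sphere and proved exponential local decay in the center of mass frame. The rate is set by scattering resonances, whose asymptotics at small Mach number were proved in [2]. A linear two-phase model is analyzed in [11]. It was conjectured in [18] that the translates of the sphere are asymptotically stable for the nonlinear equations.

The closest nonlinear result is due to Zou [20]. It gives almost global existence and decay for spherically symmetric solutions, and remarks that the method yields global symmetric solutions for a Chaplygin fluid. In that setting the interface is described by one number. Without symmetry, the results we know for inviscid compressible free boundary flows with surface tension are local in time [3, 13, 19]. Long time results for quasilinear waves outside a *fixed* obstacle can be found in [8, 12, 14, 15].

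### 1.1. The free boundary problem

Choose units in which the equilibrium radius, density and sound speed equal one, and measure pressure from its value at infinity. The liquid has a smooth equation of state with $p(1)=0$ and $p'(1)=1$, and enthalpy $h(\rho)=\int_1^\rho p'(s)\,ds/s$. Let $B(t)$ be the bubble, $\Phi$ the velocity potential, and $\kappa$ the sum of the principal curvatures of $\partial B(t)$. The equations are
$$
\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho\nabla\Phi)=0,\qquad \partial_t\Phi+\tfrac12|\nabla\Phi|^2+h(\rho)=0&&\text{outside }B(t),\\
&\text{normal velocity of }\partial B(t)=\partial_n\Phi,\qquad P_B(|B(t)|)-p(\rho)=\sigma\kappa&&\text{on }\partial B(t).
\end{aligned}\tag{1.1}
$$
Here $\sigma>0$. The gas pressure $P_B$ is a smooth function of the volume, with
$$P_B(4\pi/3)=2\sigma,\qquad \hat r_0:=-4\pi P_B'(4\pi/3)-2\sigma>0 .$$
This covers the model of [18] at every Mach, Weber and cavitation number. At the sphere, the linearized restoring force is
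$$\mathcal S_0\beta=\sigma(-\Delta_S-2)\beta-P_B'(4\pi/3)\int_{S^2}\beta .$$
On spherical harmonics of degree $l$ it has eigenvalue $\hat r_l$, where $\hat r_l=\sigma(l+2)(l-1)$ for $l\ge1$. The nonlinearity of sound waves is measured by
$$\Lambda=1+\tfrac12p''(1).$$
It vanishes for a Chaplygin fluid, $p=1-1/\rho$, and is positive for water.

We prescribe $B(0)=\{|x|<1+\beta^{\rm in}(x/|x|)\}$ and $(\Phi,\partial_t\Phi)|_{t=0}=(\Phi^{\rm in},\dot\Phi^{\rm in})$. All data are smooth, and the last two vanish for $|x|\ge R_0$, where $R_0\ge2$. The interior equations and the kinematic condition determine all time derivatives at $t=0$. The data are *compatible* if the pressure condition then holds to infinite order at $t=0$. This is necessary for smoothness, and it restricts only the Taylor coefficients of the data at the interface.

### 1.2. Summary of results and methods

1. **Existence and radiative decay (Theorem 2.2).** Small compatible data produce solutions which exist for an exponentially long time, or for all time if $\Lambda=0$. The bubble relaxes to a member of an explicit six-parameter family.

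2. **The final state need not be a sphere.** The bubble generally retains some impulse, and a moving bubble is oblate. The conjecture of [18] therefore has to be posed for the translating bubbles of Proposition 2.1.

3. **The role of the equation of state (Theorem 2.3).** If $\Lambda\ne0$, the radiated wave can steepen and break. Thus all small localized data give global smooth solutions if and only if $\Lambda=0$.

4. **Decay about a translating bubble (Theorem 5.1).** Translation changes the principal part of the linearized equations by an amount that does not decay in time. It cannot be treated as a source in an estimate that loses derivatives. We use a multiplier which vanishes at the interface. Its boundary term is the capillary energy, with the unfavorable sign. Claim 2 of Section 5 shows that this term is of lower order. At bounded frequencies we use the absence of resonances in the closed upper half plane, proved in [18], together with conservation of momentum.

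5. **Borrowed tools.** The good unknown is Alinhac's [1]. Converting boundary commutators to volume integrals is familiar from [13], and the use of Nash–Moser for local existence from [19]. Pairing a lossy decay estimate with slowly growing energies follows [14]. Pairing a degenerate multiplier with a spectral estimate is in the spirit of [4]. Section 6 uses methods of [6, 10, 15] and the null condition [9], and Section 8 adapts an argument of John [7].

**Questions left open.** We do not treat vorticity or continuation past shocks. Our decay exponents are not optimal, and our constants are not uniform in the Mach number.

### 1.3. Notation

- $r=|y|$, $\omega=y/r$, and $\Box=\partial_\tau^2-\Delta_y$. The operator $\Box^{-1}$ is the forward solution operator in $\mathbb R^{1+3}$.
- $\partial$ denotes $(\partial_\tau,\nabla_y)$, or, on the sphere, $\partial_\tau$ and the rotations. $\Gamma$ denotes any of $\partial_\tau$, $\nabla_y$, $y\wedge\nabla_y$. The $C^k$ norms of solutions include time derivatives.
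- $\chi_0(r)$ equals $1$ near $r=1$ and vanishes for $r\ge2$. For $j=1,2$, $\chi_j(r)$ vanishes for $r\le R_0+j+2$ and equals $1$ for $r\ge R_0+j+3$.
- $\zeta$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.
- $\theta=0.95$, $\varsigma=1.49$, $\mu=10^{-3}$.

## 2. Nonlinear bubble dynamics: statements of the results

**Proposition 2.1 (Translating bubbles).** *For small $V\in\mathbb R^3$, the system (1.1) has a solution*
$$\Phi=\Phi_V(x-Vt),\qquad B(t)=Vt+\{|x|<1+\beta_V(x/|x|)\},$$
*depending smoothly on $V$. The function $\beta_V$ is even, $|\partial_V^J\partial_x^I\Phi_V|\lesssim|x|^{-2-|I|}$, and*
$$\Phi_V=-\frac{V\cdot x}{2|x|^3}+O\Big(\frac{|V|^2}{|x|^2}\Big),\qquad \beta_V=\frac{|V|^2}{4\hat r_0}-\frac{3}{32\sigma}\big(3(V\cdot\omega)^2-|V|^2\big)+O(|V|^3).\tag{2.1}$$

For incompressible liquids the deformation in (2.1) is classical [17]; see [16] for an existence theorem. We extend $\Phi_V$ smoothly into the bubble.

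**Theorem 2.2 (Nonlinear stability).** *There are an integer $K$ and constants $\delta_0,c,C>0$, depending only on $p,P_B,\sigma,R_0$, with the following property. Suppose the data are compatible and*
$$\|\beta^{\rm in}\|_{C^K}+\|\Phi^{\rm in}\|_{C^K}+\|\dot\Phi^{\rm in}\|_{C^K}\le\delta\le\delta_0 .$$
*Put $T_\delta=\infty$ if $\Lambda=0$, and $T_\delta=e^{c/\delta}$ otherwise.*

(i) **Existence.** *The system (1.1) has a unique smooth solution for $0\le t<T_\delta$.*

(ii) **Decay.** *There are $V,x_0\in\mathbb R^3$ and a curve $X(t)$ such that $\partial B(t)=\{X(t)+(1+\tilde\beta(t,\omega))\omega\}$ and, for $0\le t<T_\delta$,*
$$\|\tilde\beta(t)-\beta_V\|_{C^3}+|\dot X(t)-V|\le C\delta\langle t\rangle^{-0.9},\qquad |X(t)-x_0-Vt|\le C\delta\langle t\rangle^{-0.45},$$
$$\big|\nabla_{t,x}\big[\Phi-\Phi_V(x-X(t))\big]\big|\le C\delta\,\langle x-X(t)\rangle^{-1}\langle t-|x|\rangle^{-0.9}.$$

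(iii) **Final velocity.** *Extending $\Phi^{\rm in}$ smoothly into the bubble,*
$$V=-\frac{3}{2\pi}\int_{S^2}\Phi^{\rm in}\,\omega\,d\omega+O(\delta^2).\tag{2.2}$$

**Theorem 2.3 (Breakdown).** *If $\Lambda\neq0$, there are $R_0$ and $C$ with the following property. For every small $\delta$ there are compatible data of $C^K$ norm at most $C\delta$ for which no smooth solution exists on $[0,e^{C/\delta}]$.*

**Remark 2.4.** Let $\Lambda=0$. By (2.1), the limiting bubble is a ball exactly when $V=0$. If the data are even in $x$, uniqueness forces $V=0$. If the integral in (2.2) has size comparable to $\delta$, then $V\ne0$. Such compatible data are obtained by cutting off a translating bubble away from its surface.

*Proof of Proposition 2.1.* Flatten the boundary by $y\mapsto(r+\chi_0\beta)\omega$, and seek an odd potential $\phi$ and an even $\beta$. The interior and kinematic equations are then odd, and the pressure condition is even. At $V=0$ the derivative is
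$$(\phi,\beta)\mapsto(\Delta\phi,\ \partial_r\phi|_{S^2},\ \mathcal S_0\beta).$$
This is an isomorphism between Hölder spaces in which $\phi$ decays like $r^{-7/4}$. Indeed, odd functions have no monopole, and even functions have no component in $\ker\mathcal S_0$. The implicit function theorem gives the solution, which is smooth by elliptic regularity.

For large $|x|$ we have $(\Delta-(V\cdot\nabla)^2)\Phi_V=O(|x|^{-6})$, with odd right side. Convolution with the fundamental solution gives the stated decay, also for derivatives.

To first order the flow is the classical dipole. Its pressure on the sphere is $\frac38(3(V\cdot\omega)^2-|V|^2)-\frac14|V|^2+O(|V|^3)$. Solving $\mathcal S_0\beta=-p$ gives (2.1). ∎

## 3. Adapted coordinates, linearization and momentum

### 3.1. Coordinates

Fix small $V$ and $x_0$. Let $M_V$ multiply the component of a vector along $V$ by $1-|V|^2$, and the orthogonal components by $(1-|V|^2)^{1/2}$. For $r\ge1$ define $(t,x)=\mathcal X(\tau,y)$ by
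$$t=\tau+\chi_1V\cdot y,\qquad x=x_0+Vt+y+\chi_1(M_V-I)y+\chi_0\beta(\tau,\omega)\omega .\tag{3.1}$$
Near the bubble $\tau=t$, and the interface is the radial graph $R=1+\beta$ about $x_0+Vt$. Where $\chi_1=1$, the map is a Lorentz transformation for the acoustic metric, followed by a dilation and a translation.

The unknown is $q=(\phi,\beta)$, with $\phi=\Phi\circ\mathcal X$. Let $J^\alpha$ be the mass flux $(\rho,\rho\nabla\Phi)$, pulled back as a vector density and divided by $1-|V|^2$. Then (1.1) reads $\mathcal N(q)=0$, where
$$\mathcal N_0=-\partial_\alpha J^\alpha,\qquad \mathcal N_1=-J^r|_{r=1},\qquad \mathcal N_2=\rho^{-1}(p-P_B+\sigma\kappa)|_{r=1}.$$
The operator $\mathcal N$ does not depend explicitly on $\tau$, and involves $\phi$ only through its derivatives. For $r\ge R_0+4$,
$$\mathcal N_0=\Box\phi-H^{\alpha\nu}(\partial\phi)\partial_\alpha\partial_\nu\phi,\qquad H(0)=0 .\tag{3.2}$$
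In physical variables the quadratic part of $\mathcal N_0$ is, up to a constant factor and a multiple of $\Phi_t\Box\Phi$,
$$2\nabla\Phi\cdot\nabla\Phi_t+p''(1)\Phi_t\Delta\Phi .$$
Its symbol vanishes on the light cone exactly when $\Lambda=0$. In that case (3.2) satisfies the null condition.

### 3.2. The linearized operator

To a variation $w=(\varphi,\gamma)$ of $q$ associate the good unknowns
$$\psi=\varphi-\chi_0\gamma\,\omega\cdot(\nabla\Phi)\circ\mathcal X,\qquad \eta=J^0|_{r=1}\,\gamma .$$
We identify $w$ with $(\psi,\eta)$ when convenient.

**Lemma 3.1.** *At a solution $q$ near the sphere, $\mathcal N'(q)w=Lw=(F,f_1,f_2)$, where*
$$F=-\partial_\alpha(g^{\alpha\nu}\partial_\nu\psi),\qquad f_1=\partial_\tau\eta+\operatorname{div}(v\eta)-N\psi,\qquad f_2=\mathcal S\eta-(\partial_\tau+v\cdot\nabla)\psi .\tag{3.3}$$
*Here $g$ is symmetric and close to $m=\operatorname{diag}(-1,1,1,1)$, $N=g^{r\nu}\partial_\nu$, and $v$ is a small vector field on $S^2$. The operator $\mathcal S$ is symmetric on $L^2(S^2)$. It is the sum of a second order differential operator and an operator of rank one, and it is close to $\mathcal S_0$.*

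*Proof.* The function $\psi$ is the variation of $\Phi$ at a fixed physical point. At such a point the mass flux varies by $\rho\,(0,\nabla\psi)-\rho\,p'(\rho)^{-1}(1,\nabla\Phi)D\psi$, where $D=\partial_t+\nabla\Phi\cdot\nabla$. Pulling back defines the symmetric tensor density $g$.

The variation of $\mathcal X$ pulls back to a radial vector field $\Xi$, proportional to $\gamma$ and equal to $\gamma\partial_r$ at $r=1$. The formula for the Lie derivative of a density gives
$$\delta J^\alpha=g^{\alpha\nu}\partial_\nu\psi+\partial_\nu(\Xi^\nu J^\alpha-\Xi^\alpha J^\nu)-\Xi^\alpha\mathcal N_0 .\tag{3.4}$$
Its divergence and its radial component give $F$ and $f_1$, with $v=J^{\rm tan}/J^0$.

On the interface $D=\partial_\tau+v\cdot\nabla$, and the pressure varies by $-\rho D\psi+\gamma\,\partial_Rp$. This gives $f_2$, with
$$\rho\,\mathcal S\eta=\sigma\,\delta\kappa-P_B'\int R^2\gamma+\gamma\,\partial_Rp .$$
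Since $R^2\kappa$ is the $L^2(S^2)$ gradient of the area, $\mathcal S$ is symmetric. ∎

Put $\langle f,w'\rangle=\int F\psi'+\int_{S^2}(f_1\psi'+f_2\eta')$. Integration by parts gives
$$
\begin{aligned}
\langle Lw,w'\rangle={}&\int\big(-\partial_\tau(g^{0\nu}\partial_\nu\psi)\,\psi'+g^{i\nu}\partial_\nu\psi\,\partial_i\psi'\big)\\
&+\int_{S^2}\big(\partial_\tau\eta+\operatorname{div}(v\eta)\big)\psi'+\big(\mathcal S\eta-\partial_\tau\psi-v\cdot\nabla\psi\big)\eta' .
\end{aligned}\tag{3.5}
$$
If $q$ is independent of $\tau$, then $L=L_0+L_1\partial_\tau+L_2\partial_\tau^2$. By (3.5), $L_0$ and $L_2$ are symmetric and $L_1$ is antisymmetric.

### 3.3. Zero modes and momentum

Let $q_{V,\xi}=(\phi_{V,\xi},\beta_{V,\xi})$ be the bubble with velocity $V$ and center $x_0+\xi+Vt$, written in the coordinates (3.1). It is independent of $\tau$. For $r\ge2$ it has $g-m=O(|V|r^{-3})$, and for $\xi=0$ this holds up to the boundary.

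Differentiate the family of translating bubbles in position and in velocity, keeping the coordinates fixed. This gives solutions $Z_j=\partial_{\xi_j}q_{V,\xi}$ and $\tau Z_j+Y_j$ of $Lw=0$. Hence
$$L_0Z_j=0,\qquad L_0Y_j=-L_1Z_j,\qquad \langle L_1Z_k,Z_j\rangle=-\langle Y_k,L_0Z_j\rangle=0 .\tag{3.6}$$
The potentials of $Z_j$ and $Y_j$ are $O(|V|r^{-3})$ and $O(r^{-2})$, and each derivative gains $r^{-1}$. At $V=\xi=0$ we have $Z_j=(0,\omega_j)$ and $Y_j=(-\omega_j/2r^2,0)$.

For a function $b(\tau)\in\mathbb R^3$, which will be a correction to the velocity, define
$$
\begin{aligned}
\mathcal L^\xi(w,b)&=Lw+b_jL_1Z_j+\dot b_jL_2Z_j=L\Big(w+Z_j\textstyle\int b_j\,d\tau\Big),\\
\mathcal P^\xi_j(w,b)&=\langle L_0w,Y_j\rangle+\langle L_2(\partial_\tau w+b_kZ_k),Z_j\rangle .
\end{aligned}
$$
We drop the superscript when $\xi=0$. The functional $\mathcal P^\xi$ is the linearized momentum. For fixed $\xi$, (3.6) gives
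$$\frac{d}{d\tau}\mathcal P_j^\xi=\langle\mathcal L^\xi(w,b),Z_j\rangle .\tag{3.7}$$
By (3.5), $\mathcal P^\xi$ involves the potential only through $\partial\psi$, integrated against a weight $O(r^{-3})$. At $V=\xi=0$ it equals $-\int_{S^2}\varphi\,\omega$.

## 4. Energy estimates without loss of derivatives

Put $\|w\|^2=\|\partial\psi\|_{L^2}^2+\|\eta\|_{H^1}^2$ and
$$\mathcal E(w)=\frac12\int\big(-g^{00}(\partial_\tau\psi)^2+g^{ij}\partial_i\psi\,\partial_j\psi\big)+\int_{S^2}\Big(\frac12\eta\,\mathcal S\eta-\eta\,v\cdot\nabla\psi\Big).$$
Near the sphere, $\mathcal E+C\|\eta\|_{L^2}^2\simeq\|w\|^2$. Taking $w'=(\partial_\tau\psi,\partial_\tau\eta)$ in (3.5) gives
$$\frac{d\mathcal E}{d\tau}=\int F\,\partial_\tau\psi+\int_{S^2}(f_1\partial_\tau\psi+f_2\partial_\tau\eta)+O(a\|w\|^2),\tag{4.1}$$
where $a$ bounds the time derivatives of the coefficients.

Consider a solution on $0\le\tau\le T$, with $T\ge3$ and bounded spatial support. Let $\mathcal U=(\nabla_{t,x}\Phi)\circ\mathcal X$ and $I_j=[j-1,j+1]\cap[0,T]$ for $1\le j\le T$. Put
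$$E_n(\tau)=\sup_{[0,\tau]}\sum_{|I|\le n}\big(\|\partial^I\mathcal U\|_{L^2}+\|\partial^I\beta\|_{H^1}\big),\qquad a_j=\sup_{I_j}\big(\|\partial_\tau\mathcal U\|_{C^2}+\|\partial_\tau\beta\|_{C^3}\big).$$

**Proposition 4.1.** *Let $n\ge10$. If $\epsilon=|V|+\|\mathcal U\|_{C^3}+\|\beta\|_{C^4}$ is sufficiently small, depending on $n$, then*
$$E_n(\tau)\le C\big(E_n(2)+E_0(\tau)+|V|\big)\exp\Big(C\sum_{j\le\tau}a_j\Big).$$

*Proof.* The difficulty is that $E_n$ does not control $\partial_\tau^{n+1}\beta$.

**Step 1: Products.** Give $\partial^I\mathcal U$ the *order* $|I|$, and $\partial^I\beta$ the order $|I|-1$. The *weight* of a factor is its order, except that $\partial_\tau^k\beta$ has weight $k$. Thus $E_n$ controls all factors of weight at most $n$. Factors involving $\beta$ are extended to the liquid with $\chi_0$.

Call an *error* a sum of products, with bounded coefficients, of the following kind. There are at least two factors, each contains a $\partial_\tau$ and has weight at most $n$, and the total order is at most $n+1$. On a unit time interval $I\subset I_j$,
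$$\|\text{error}\|_{L^2(I;L^2)}\lesssim a_jE_n(\max I).\tag{4.2}$$
Indeed, factors of weight at most $3$ are bounded by $a_j$. If $k\ge2$ factors remain, write them as derivatives of factors of weight $3$ containing a $\partial_\tau$. The number of extra derivatives is at most $n+1+k-3k\le n-3$. The Gagliardo–Nirenberg product inequality on the slab gives (4.2).

If the factors need not contain $\partial_\tau$, (4.2) holds with $\epsilon$ in place of $a_j$. Products of total order at most $n$ with weights at most $n-1$ obey the same bounds at each time, by the Sobolev inequality in $\tau$. We write $\mathcal C$ for sums of such products in which every factor contains a $\partial_\tau$, with coefficients depending smoothly on quantities of order at most zero. Then $\mathcal C$ and $\partial\mathcal C$ are errors.

**Step 2: Differentiating the equations.** Set
$$\psi=\partial_\tau^n\phi-\partial_\tau^n\mathcal X\cdot\mathcal U-n\,\partial_\tau^{n-1}\mathcal X\cdot\partial_\tau\mathcal U,\qquad \eta=J^0\partial_\tau^n\beta .$$
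From $\partial_\alpha\phi=\partial_\alpha\mathcal X\cdot\mathcal U$ and the Leibniz rule,
$$\partial_\alpha\psi=\partial_\alpha\mathcal X\cdot\partial_\tau^n\mathcal U-\partial_\tau^n\mathcal X\cdot\partial_\alpha\mathcal U+\sum_{k=1}^{n-2}\binom nk\partial_\alpha\partial_\tau^k\mathcal X\cdot\partial_\tau^{n-k}\mathcal U-n\,\partial_\tau^{n-1}\mathcal X\cdot\partial_\alpha\partial_\tau\mathcal U .$$
The last term in the definition of $\psi$ has removed the summand $k=n-1$. By symmetry of the Hessian of $\Phi$, the physical gradient of $\psi$ satisfies
$$\nabla_{t,x}\psi=\dot{\mathcal U}+\mathcal C,\qquad \dot{\mathcal U}:=\partial_\tau^n\mathcal U-\partial_\tau^n\mathcal X\cdot\nabla_{t,x}\mathcal U.\tag{4.3}$$

Now apply $\partial_\tau^n$ to the three equations, written as follows.

- The interior equation is linear in $\partial\mathcal U$, with coefficients depending on $\mathcal U$ and $\partial\mathcal X$.
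- The kinematic condition expresses $\partial_\tau\beta$ as a function of $\mathcal U,\beta,\nabla\beta$.
- The pressure condition is $R^2(p-P_B)+\sigma(\operatorname{div}\mathsf a+\mathsf a_0)=0$, where $\mathsf a,\mathsf a_0$ are functions of $\beta,\nabla\beta$.

The terms with all derivatives on one factor form the linearized equations (3.3), with $\dot{\mathcal U}$ in place of $\nabla_{t,x}\psi$. In the other terms each factor receives at most $n-1$ derivatives. With (4.3), we obtain
$$Lw=(F,\ \mathcal C_1,\ \mathcal C_2+\mathcal K).$$
Here $F$ is an error, and we may take $\mathcal C_1,\mathcal C_2$ supported in $r\le2$. The term $\mathcal K$ consists of $(\rho R^2)^{-1}\operatorname{div}\mathcal C_3$ and of terms from the volume, all built from $\beta$ alone apart from their coefficients. By the interpolation of Step 1, $\mathcal K$ and $\partial_\tau\mathcal K$ satisfy the bounds for $\mathcal C$ and $\partial\mathcal C$, with $H^{-1}(S^2)$ in place of $L^2$.

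**Step 3: The boundary terms in (4.1).** With the measure $dr\,d\omega$ on the right,
$$\int_{S^2}\mathcal C_1\partial_\tau\psi=-\frac d{d\tau}\int\mathcal C_1\partial_r\psi+\int(\partial_\tau\mathcal C_1\,\partial_r\psi-\partial_r\mathcal C_1\,\partial_\tau\psi).$$
Testing (3.5) with $(\mathcal C_2,0)$ gives
$$\int_{S^2}\mathcal C_2\partial_\tau\eta=\frac d{d\tau}\int\mathcal C_2g^{0\nu}\partial_\nu\psi+\int(F\mathcal C_2-g^{\alpha\nu}\partial_\nu\psi\,\partial_\alpha\mathcal C_2)+\int_{S^2}(\mathcal C_1-\operatorname{div}(v\eta))\,\mathcal C_2 .$$
In $\int\mathcal K\,\partial_\tau\eta$ we integrate by parts in time. By (4.2), the total derivatives contribute $O(\epsilon E_n^2)$, and the other terms contribute $O(a_jE_n^2)$ on each unit interval. Hence, for $\tau\ge2$,
$$\|w(\tau)\|^2\lesssim E_n(2)^2+\|\eta(\tau)\|_{L^2}^2+\epsilon E_n(\tau)^2+\sum_{j\le\tau}a_jE_n(j)^2 .$$
The kinematic condition and the trace inequality give $\|\eta\|_{L^2}^2\lesssim E_{n-1}E_n+\epsilon E_n^2$.

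**Step 4: Spatial derivatives.** Write $\mathcal U=(\mathcal U_0,\mathcal U')$. Up to terms that are nonlinear or carry a factor $V$, the equations are
$$\nabla\mathcal U_0=\partial_\tau\mathcal U',\qquad\operatorname{div}\mathcal U'=\partial_\tau\mathcal U_0,\qquad\operatorname{curl}\mathcal U'=0,$$
with $\mathcal U'\cdot\omega=\partial_\tau\beta$ and $\mathcal S_0\beta=\mathcal U_0$ at $r=1$.

Apply $\partial_\tau^k$ for $k=n-1,\dots,0$ in turn. The div–curl estimate bounds $\partial_\tau^k\mathcal U$ in $H^{n-k}$ by $\partial_\tau^{k+1}\mathcal U$ in $H^{n-k-1}$ and $\partial_\tau^{k+1}\beta$ in $H^{n-k}$. The last equation then bounds $\partial_\tau^k\beta$ in $H^{n-k+1}$. The omitted terms either have a top order factor with a small coefficient or are covered by Step 1. Using (4.3),
$$E_n(\tau)\lesssim\sup_{[0,\tau]}\|w\|+E_{n-1}(\tau)+\epsilon E_n(\tau)+|V| .$$
Interpolation on unit slabs gives $E_{n-1}\le\epsilon'E_n+C_{\epsilon'}E_0$ for any $\epsilon'>0$. The discrete Gronwall inequality completes the proof. ∎

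## 5. Linearized dynamics about a translating bubble

In this section $L$ is the linearization at $q_{V,0}$. At each time put
$$|w,b|_k=\sum_{|I|\le k}\big(\|r^{-\varsigma}\partial^I\partial\varphi\|_{L^2}+\|\partial^I\gamma\|_{H^1}+|\partial^Ib|\big),$$
$$|f|_k^+=\sum_{|I|\le k}\big(\|r^{\varsigma}\partial^IF\|_{L^2}+\|\partial^I(f_1,f_2)\|_{L^2}\big).$$
Let $\|w,b\|_{k,\theta}$ and $\|f\|^+_{k,\theta}$ be the norms of these quantities in $L^2((0,T),\langle\tau\rangle^{2\theta}d\tau)$. Since $\varsigma<3/2$, we have
$$r^{-3}\in r^{-\varsigma}L^2,\qquad r^{-3}\cdot r^{\varsigma}L^2\subset r^{-\varsigma}L^2,\qquad|\mathcal P|\lesssim|w,b|_1 .\tag{5.1}$$

**Theorem 5.1.** *For each $k$ there are $k'$ and $C$ such that the following holds for all small $V$ and all $T\ge3$. Let $(w,b)$ be smooth for $\tau\le T$, with values in every Sobolev space. Suppose it vanishes for $\tau\le0$ and $\int_{S^2}\gamma\,\omega=0$. Then*
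$$\|w,b\|_{k,\theta}\le C\big(\|\mathcal L(w,b)\|^+_{k',\theta}+\|\langle\tau\rangle^\theta\mathcal P(w,b)\|_{L^2(0,T)}\big).$$

We first replace $\partial_\tau$ by a complex number $s$ with $0<\operatorname{Re}s\le1$. We write $\lambda=|s|$, $\partial=(s,\nabla)$, and $\|f\|=\|r^\varsigma F\|_{L^2}+\|(f_1,f_2)\|_{H^{1/2}}$. All functions lie in every Sobolev space, and $\|\cdot\|_S$ is the $L^2(S^2)$ norm.

For a real vector field $X$ and a real function $\mathfrak w$, direct differentiation gives
$$\operatorname{Re}\big[\partial_\alpha(g^{\alpha\nu}\partial_\nu\psi)\,\overline{(X\psi+\mathfrak w\psi)}\big]=\partial_\alpha\mathcal J^\alpha-\mathcal B,\tag{5.2}$$
where
$$
\begin{aligned}
\mathcal J^\alpha&=\operatorname{Re}g^{\alpha\nu}\partial_\nu\psi\,\overline{(X\psi+\mathfrak w\psi)}-\tfrac12X^\alpha g(d\psi,d\bar\psi),\\
\mathcal B&=\operatorname{Re}g^{\alpha\nu}(\partial_\alpha X^\iota)\partial_\nu\psi\,\partial_\iota\bar\psi-\tfrac12(Xg)(d\psi,d\bar\psi)+(\mathfrak w-\tfrac12\operatorname{div}X)\,g(d\psi,d\bar\psi)+\operatorname{Re}g(d\mathfrak w,d\psi)\bar\psi .
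\end{aligned}
$$
In the frequency domain, $\partial_0\mathcal J^0$ means $2\operatorname{Re}s\;\mathcal J^0$.

### 5.1. High frequencies

**Proposition 5.2.** *There is $\lambda_0$ such that, for small $V$ and $\lambda\ge\lambda_0$, solutions of $L(s)w=f$ satisfy*
$$\|r^{-\varsigma}\partial\psi\|_{L^2}+\|\eta\|_{H^1}\lesssim\lambda^2\|f\| .$$

*Proof.* Let $\mathsf f=1-r^{-1/2}$ and
$$\mathcal M^2=\int r^{-3/2}\big(|N\psi|^2+\mathsf f\,|\partial\psi|^2\big),\qquad \mathcal I=\|\partial\psi\|_{L^2(r\le2)} .$$

**Claim 1.** $\|\psi\|_{L^2(r\le3)}\lesssim\lambda^{-2/3}\mathcal M$ and $\|\psi\|_S\lesssim\lambda^{-1/3}\mathcal M$.

We have $2\operatorname{Re}\bar\psi N\psi=g^{ri}\partial_i|\psi|^2+O(|\psi|^2)$. Multiply by $r-1$, cut off to $r-1\le2\ell$, and integrate. For small $\ell$ this gives
$$\|\psi\|_{L^2(r\le3)}^2\lesssim\ell^2\|N\psi\|_{L^2(r\le2)}^2+\|\psi\|_{L^2(1+\ell\le r\le3)}^2\lesssim(\ell^2+\ell^{-1}\lambda^{-2})\mathcal M^2 .$$
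Take $\ell=\lambda^{-2/3}$. Multiplying the same identity by $\chi_0$ gives the trace bound.

**Claim 2.** $\|\eta\|_{H^1}^2\lesssim\lambda^{-1}\mathcal I^2+\|\psi\|_S^2+\|f\|^2$.

Let $\Pi=\pi(-\lambda^{-2}\Delta_S)$, where $\pi$ is smooth, equals $1$ near $0$, and vanishes on $[\frac14,\infty)$. Divided by $g^{rr}$, the interior equation is
$$\partial_r^2\psi+P_1\partial_r\psi+P_2\psi=-F/g^{rr}.$$
Here $P_j$ is a differential operator of order $j$ on $S^2$, with $s$ counted as a derivative. The operator $\Pi$ is a semiclassical pseudodifferential operator of order $-\infty$ with parameter $1/\lambda$ [21, Ch. 14]. Hence $\|[P_j,\Pi]\|_{L^2\to L^2}\lesssim\lambda^{j-1}$. So $\Pi\psi$ solves the wave equation with a source of size $\mathcal I+\|f\|$ in $L^2(r\le2)$.

Apply (5.2) to $\Pi\psi$, with $X=\chi_0N$ and $\mathfrak w=0$. The flux at $r=1$ is
$$\tfrac12\big(|\partial_r\Pi\psi|^2+\lambda^2|\Pi\psi|^2-|\nabla_S\Pi\psi|^2\big)+O(|V|)\,|\partial\Pi\psi|^2 .$$
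Since $\|\nabla_S\Pi\psi\|_S\le\frac12\lambda\|\Pi\psi\|_S$, its integral is coercive. Thus
$$\|\partial_r\Pi\psi\|_S+\lambda\|\Pi\psi\|_S\lesssim\mathcal I+\|f\| .\tag{5.3}$$
Divide the kinematic condition by $g^{rr}=1+O(|V|)$ and apply $\Pi$. Using (5.3) and $\lambda\|(1-\Pi)\eta\|_S\lesssim\|\eta\|_{H^1}$, and absorbing a term $|V|\lambda\|\eta\|_S$, we get
$$\lambda\|\eta\|_S\lesssim\mathcal I+\|\psi\|_S+\|\eta\|_{H^1}+\|f\| .\tag{5.4}$$
Next test the pressure condition with $\bar\eta$, and split $s\psi=s\Pi\psi+s(1-\Pi)\psi$. The second piece is bounded in $H^{-1}$ by $C\|\psi\|_S$. Therefore
$$\|\eta\|_{H^1}^2\lesssim(\mathcal I+\|f\|+\|\eta\|_S)\|\eta\|_S+\|\psi\|_S\|\eta\|_{H^1}.$$
Inserting (5.4) proves Claim 2.

**Claim 3.** For smooth $\mathfrak w$, $\big|\int_{S^2}\mathfrak w\,N\psi\,\bar\psi\big|\lesssim\|\eta\|_{H^1}^2+\|\psi\|_S^2+\|f\|^2$.

Substitute the kinematic condition and integrate by parts on $S^2$. The main term is $\int\mathfrak w\,\eta\,(s\bar\psi-v\cdot\nabla\bar\psi)$. By the pressure condition, the bracket equals $2\operatorname{Re}s\,\bar\psi-\mathcal S\bar\eta+\bar f_2$. This proves Claim 3.

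Testing the interior equation with a cutoff of $\bar\psi$ gives
$$\mathcal I^2\lesssim\lambda^2\|\psi\|^2_{L^2(r\le3)}+\Big|\int_{S^2}N\psi\,\bar\psi\Big|+\|f\|^2 .$$
For large $\lambda$, the three claims then yield
$$\mathcal I^2\lesssim\lambda^{2/3}\mathcal M^2+\|f\|^2,\qquad\|\eta\|_{H^1}^2+\|\psi\|_S^2\lesssim\lambda^{-1/3}\mathcal M^2+\|f\|^2 .\tag{5.5}$$
Since $L_1$ is antisymmetric,
$$\operatorname{Re}\langle f,\overline{sw}\rangle=\operatorname{Re}s\,\big(\lambda^2\langle L_2w,\bar w\rangle+\langle L_0w,\bar w\rangle\big).$$
Hence
$$\operatorname{Re}s\,\|\partial\psi\|_{L^2}^2\lesssim\|\eta\|_{H^1}^2+\lambda\|f\|(\mathcal M+\|f\|).\tag{5.6}$$

Finally use (5.2) with $X=\mathsf fN$ and $\mathfrak w=\frac12\operatorname{div}X-\frac14\mathsf fr^{-3/2}$. Write $\nabla_{\rm ang}=r^{-1}\nabla_S$. Then
$$\mathcal B=\tfrac12r^{-3/2}|N\psi|^2+\mathsf f\Big(r^{-1}|\nabla_{\rm ang}\psi|^2-\tfrac14r^{-3/2}g(d\psi,d\bar\psi)+O(|V|r^{-3})|\partial\psi|^2\Big)+O(r^{-2})|\psi||\partial\psi| .$$
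The perturbation of the metric carries the same factor $\mathsf f$ as the positive terms. Therefore
$$\int\mathcal B\ge c\mathcal M^2-C\lambda^{-1}(\mathcal I^2+\mathcal M^2).$$
The term $\partial_0\mathcal J^0$ is bounded by (5.6). Since $X$ vanishes at $r=1$, the boundary flux is the quantity in Claim 3. With (5.5) we conclude that
$$\mathcal M^2\lesssim\lambda^{-1/3}\mathcal M^2+\lambda\|f\|(\mathcal M+\|f\|).$$
Thus $\mathcal M\lesssim\lambda\|f\|$ for large $\lambda$, and (5.5) finishes the proof. ∎

### 5.2. All frequencies

**Proposition 5.3.** *For small $V$, $0<\operatorname{Re}s\le1$ and $\int\gamma\,\omega=0$,*
$$\|r^{-\varsigma}\varphi\|_{L^2}+\|\gamma\|_S+|b|\lesssim\langle s\rangle^3\big(\|\mathcal L(s)(w,b)\|+|\mathcal P(s)(w,b)|\big).$$

*Proof.* For $\lambda\ge\lambda_0$, apply Proposition 5.2 to $w+s^{-1}b\cdot Z$. The first moments of its displacement control $s^{-1}b$.

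For $\lambda\le\lambda_0$ we argue by contradiction. Suppose $V_n\to0$ and $s_n\to s$, the left sides equal one, and the right sides tend to zero. Elliptic estimates for the Neumann problem and for $\mathcal S$ bound $r^{-\varsigma}\varphi_n$ in $H^2$ and $\gamma_n$ in $H^{5/2}$. By (5.1), along a subsequence, $(s_n^2-\Delta)(\chi_1\varphi_n)$ converges in $r^{-\varsigma}L^2$ to a compactly supported function.

The kernel $e^{-s|y-y'|}/4\pi|y-y'|$ is Hilbert–Schmidt from $r^{-\varsigma}L^2$ to $r^{\varsigma}L^2$, and it depends continuously on $s$ in $\operatorname{Re}s\ge0$. So $(w_n,b_n)$ converges strongly to a nonzero outgoing solution of
$$(s^2-\Delta)\psi=0,\qquad\partial_r\psi=s\eta+b\cdot\omega,\qquad s\psi=\mathcal S_0\eta,\qquad\int_{S^2}\eta\,\omega=\int_{S^2}\psi\,\omega=0 .$$
The last condition comes from the momentum.

Expand in spherical harmonics. For $l\ne1$ this is the resonance problem of [18], which has no nontrivial solution with $\operatorname{Re}s\ge0$ [18, Theorem 6.1]. For $l=1$ it is the Dirichlet problem. We recall the argument, which covers both cases. For one harmonic and $s\ne0$, Green's identity gives
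$$\operatorname{Re}s\Big(\int_{r<R}|\partial\psi|^2+\hat r_l\|\eta\|_S^2\Big)=\operatorname{Re}\int_{r=R}\bar s\,\partial_r\psi\,\bar\psi .$$
If $\operatorname{Re}s>0$, the right side tends to zero as $R\to\infty$. If $\operatorname{Re}s=0$, it tends to a negative multiple of the squared outgoing amplitude. In both cases $\psi=0$, and then $\eta=0$ and $b=0$.

If $s=0$, then $\eta=0$, and each harmonic of $\psi$ is a decaying harmonic function with zero Neumann or Dirichlet data. Again $\psi=0$ and $b=0$, a contradiction. ∎

### 5.3. Proof of Theorem 5.1

**Step 1: The estimate without time weight.** We prove it with $\|r^{-\varsigma}\varphi\|_{L^2}$ included in the norm on the left. Extend $f=\mathcal L(w,b)$ by a bounded extension operator, so that it vanishes for $\tau\ge T+1$. Add to $f_2$ a term $c\cdot\omega$ times a bump function in $(T,T+1)$. By (3.7) we may choose $c$ so that $\mathcal P=0$ for $\tau\ge T+1$, and $|c|$ is bounded by the right side of the estimate.

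Solve $L\mathbf w=f$ for all time (Appendix A), and write $\mathbf w=w+\xi\cdot Z$ with $\int\gamma\,\omega=0$. By uniqueness, $(w,\dot\xi)$ extends the given $(w,b)$.

This solution grows at most polynomially. For $\tau\ge T+1$ its energy $\frac12\langle L_2\partial_\tau\mathbf w,\partial_\tau\mathbf w\rangle+\frac12\langle L_0w,w\rangle$ is constant. The form $L_0$ is coercive on $\int\gamma\,\omega=0$, because this is so at $V=0$. Testing with $(\chi_0\omega_j,0)$ then gives $\xi=O(\tau)$. The same applies to time derivatives, and elliptic estimates give the spatial derivatives.

We may therefore take the Laplace transform on $\operatorname{Re}s=\epsilon>0$. Proposition 5.3 and elliptic regularity bound any number of derivatives, with a polynomial loss in $s$. By (3.7), $s\mathcal P$ is controlled by $f$. Plancherel's theorem and $\epsilon\to0$ give the estimate.

**Step 2: The time weight.** Put $\varpi=(1+\tau)^\theta$, $G=\Box(\chi_1\varphi)$ and
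$$e=\Box^{-1}(\varpi G)-\varpi\,\Box^{-1}G .$$
By (5.1) and Step 1, $G$ and its derivatives are bounded in $L^2_\tau(r^{-\varsigma}L^2)$ by the right side of the theorem. The kernel of $\Box^{-1}$ is supported on $\tau-\tau'=|y-y'|$, where $|\varpi(\tau)-\varpi(\tau')|\le|y-y'|^\theta$. Hence
$$\|e(\cdot,y)\|_{L^2(0,T)}\le\int|y-y'|^{\theta-1}\|G(\cdot,y')\|_{L^2(0,T)}\,dy' .$$
The kernel $\langle y\rangle^{-\varsigma}|y-y'|^{\theta-1}\langle y'\rangle^{-\varsigma}$ is square integrable, because $\varsigma>\theta+\frac12$ and $2\varsigma>\theta+2$. So $e$ is bounded in $L^2_\tau(r^{\varsigma}L^2)$. The same holds for its derivatives, since the derivatives of $\varpi$ are bounded.

Apply Step 1 to $(\varpi w+(\chi_2e,0),\ \varpi b)$. We have $\Box e=-[\Box,\varpi](\chi_1\varphi)$, which cancels the only commutator whose coefficients do not decay in $r$. Thus the source is $\varpi\mathcal L(w,b)$, plus derivatives of $w,b,e$ with coefficients $O(r^{-3})$. The momentum is $\varpi\mathcal P(w,b)$, plus terms bounded by the unweighted norms of $w,b,e$. All the additional terms have already been estimated. ∎

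## 6. Estimates for the wave equation away from the bubble

Fix a large $R_1$, and put
$$\bar\tau=\tau+R_1,\qquad u=\bar\tau-r,\qquad\underline u=\bar\tau+r,\qquad\partial_\pm=\partial_\tau\pm\partial_r .$$
The sources below are supported in $\{\tau\ge0,\ r\ge1,\ u\ge1\}$, where $\bar\tau\lesssim ru$. They need only be given for $\tau\le T$.

**Lemma 6.1.** *Let $0<\epsilon<a<1$.*

(i) *If $|G|\le r^{-3+\epsilon}u^{-a}$, then $|\Box^{-1}G|\lesssim\langle r\rangle^{-1}u^{-a+\epsilon}$.*

(ii) *If $|G|\le r^{-2+\epsilon}\bar\tau^{-1}u^{-a}$, then $|\Box^{-1}G|\lesssim\bar\tau^{-1}u^{-a+\epsilon}$.*

*Proof.* The fundamental solution is positive. Comparison with a radial source gives
$$|\Box^{-1}G|\lesssim\frac1r\int_u^{\underline u}\!\!\int_1^ur'\sup_\omega|G|\,du'\,d\underline u',$$
and $r'\simeq\langle\underline u'-u'\rangle$ on the support.

In (i), the $\underline u'$ integral is $O(\min(1,r)\langle u-u'\rangle^{-1+\epsilon}u'^{-a})$. Now integrate in $u'$. In (ii), the $u'$ integral is $O(\underline u'^{-2+\epsilon}u^{1-a})$, and $r^{-1}\int_u^{\underline u}\underline u'^{-2+\epsilon}d\underline u'\lesssim\bar\tau^{-1}u^{-1+\epsilon}$. ∎

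**Lemma 6.2.** *Let $Q$ be supported in $r\ge2$, with $|\Gamma^{\le2}Q|\le r^{-2}\bar\tau^{0.01}u^{-1.8}$.*

(i) *With the integral taken at fixed $u$ and $\omega$,*
$$|\partial\Box^{-1}Q|\lesssim\langle r\rangle^{-1}\Big(u^{-0.95}+\int_0^rr'|Q|\,dr'\Big).$$

(ii) *If also $|\partial_+Q|\le r^{-1.99}\bar\tau^{-1}u^{-0.7}$, then $|\partial\Box^{-1}Q|\lesssim\bar\tau^{-0.98}u^{-0.6}$.*

*Proof.* For each Cartesian derivative there are smooth $c_\pm(\omega)$ with
$$r\,\partial Q=\partial_-(rc_-Q)+\partial_+(rc_+Q)+O(|\Gamma^{\le1}Q|).$$
Define $\Theta_-$ by $\partial_+(r\Theta_-)=rc_-Q$, with $\Theta_-=0$ for $r\le2$. Define $\Theta_+$ by $\partial_-(r\Theta_+)=rc_+Q$, with $\Theta_+=0$ for $u\le1$. Integration along the characteristics gives
$$|r\Theta_-|\lesssim\bar\tau^{0.02}u^{-1.8},\qquad|r\Theta_+|\lesssim\bar\tau^{-0.99},$$
and the same bounds for $\Delta_S\Theta_\pm$. Recall that $\Box\Theta=r^{-1}\partial_+\partial_-(r\Theta)-r^{-2}\Delta_S\Theta$.

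For (i), we obtain $\Box(\Theta_-+\zeta(r)\Theta_+)-\partial Q=O(r^{-2.98}u^{-0.99})$. Apply Lemma 6.1(i), and bound $r\Theta_-$ by its defining integral.

For (ii), we obtain $\Box\Theta_--\partial Q=O(r^{-1.98}\bar\tau^{-1}u^{-0.7})$. Apply Lemma 6.1(ii). ∎

**Lemma 6.3** (cf. [15]). *Let $\varphi$ be supported in $r\ge2$, with compact support at each time, and let $k^{\alpha\nu}$ be small. Put $G=\Box\varphi-k^{\alpha\nu}\partial_\alpha\partial_\nu\varphi$ and $[\varphi]=|\partial\varphi|+|\varphi|/r$. Then*
$$\sup_\tau\|[\varphi]\|_{L^2}^2+\iint r^{-3/2}[\varphi]^2\lesssim\|\partial\varphi(0)\|_{L^2}^2+\iint\Big(|G|+\big(|\partial k|+|k|/r\big)|\partial\varphi|\Big)[\varphi].$$

*Proof.* Use (5.2) with $g=m+k$, $X=4\partial_\tau+\mathsf f\partial_r$ and $\mathfrak w=\mathsf f/r$. By Hardy's inequality, $-\int\mathcal J^0\simeq\|[\varphi]\|^2_{L^2}$. For $k=0$, after one integration by parts, the bulk term is
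$$\tfrac14r^{-3/2}\big(|\partial_\tau\varphi|^2+|\partial_r\varphi|^2\big)+\big(r^{-1}-\tfrac54r^{-3/2}\big)|\nabla_{\rm ang}\varphi|^2+\tfrac38r^{-7/2}\varphi^2 .$$
This is coercive for $r\ge2$. The terms containing $k$ are those displayed on the right. ∎

## 7. Long time nonlinear analysis; Proof of Theorem 2.2

### 7.1. Choice of frame and the a priori estimate

By finite propagation speed, $\Phi=0$ for $|x|\ge R_0+|t|$. Choose $R_1\ge2R_0+10$ so large that $\phi=0$ for $u\le3$, for all small $V,x_0$.

Suppose the solution is defined for $0\le\tau\le T$ in the coordinates (3.1), where $T\ge3$. Define the small vector $\xi(\tau)$ by $\int(\beta-\beta_{V,\xi})\,\omega=0$, and put
$$b=\dot\xi,\qquad\gamma=\beta-\beta_{V,\xi(\tau)},\qquad\varphi=\phi-\zeta(u)\,\phi_{V,\xi(\tau)},\qquad w=(\varphi,\gamma).$$
Then $\varphi$ is supported in $u\ge1$. We choose the frame at the *final* time, by requiring
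$$\xi(T)=0,\qquad\mathcal P(w,b)(T)=0 .\tag{7.1}$$
Let
$$D_1=\|w,b\|_{10,\theta},\qquad D_2=\sup r\,u^{0.9}|\Gamma^{\le3}\partial\varphi| .$$
Call $(T,V,x_0)$ *admissible* if (7.1) holds and $|V|+D_1+D_2\le A\delta$. Constants in $\lesssim$ are independent of $A$, while those in $\lesssim_A$ may depend on it. We take $\delta$ small depending on $A$.

Take $k'$ from Theorem 5.1 with $k=10$, and $k_0$ from Proposition A.1. Then choose
$$k_1=k'+k_0+20,\qquad n'\gg k_1/\mu,\qquad k_2=n'+10,\qquad n\gg k_2/\mu .$$
Choose $K$ so that Proposition A.1 bounds $n+5$ derivatives of the solution by $C\delta$ for $t\le5$.

**Proposition 7.1.** *There is $C_0$, independent of $A$, and for each $A$ there is $c>0$, such that the following holds for small $\delta$. If $(T,V,x_0)$ is admissible, and either $\Lambda=0$ or $T\le2e^{c/\delta}$, then*
$$|V|+D_1+D_2\le C_0\delta,$$
*and (2.2) holds.*

*Proof.* By (7.1) and the Cauchy–Schwarz inequality,
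$$|\xi(\tau)|\lesssim A\delta\,\bar\tau^{-0.45}.\tag{7.2}$$
For $\tau\le3$ the bubble is within $O(\delta)$ of the unit sphere. So on this interval $x_0+\xi$, $w$ and $b$ are $O(\delta+|V|)$, together with their derivatives.

**Step 1: High derivatives.** Let
$$\tilde a_j=\sup_{I_j}\big(\|\Gamma^{\le3}\partial\varphi\|_{L^\infty}+\|\gamma\|_{C^4}+\|b\|_{C^4}\big),$$
and let $d_j$ be the $L^2(I_j)$ norm of $|w,b|_{10}$. Then $\sum j^{2\theta}d_j^2\lesssim D_1^2$.

For $r\le j^{1/10}$, the Sobolev inequality gives $|\Gamma^{\le3}\partial\varphi|\lesssim r^{3+\varsigma}d_j\le j^{0.449}d_j$. This is summable, because $\theta-0.449>\frac12$. For $r\ge j^{1/10}$ the same quantity is $O(D_2/j)$. Therefore
$$\sum_{j\le\tau}\tilde a_j\lesssim A\delta\log\bar\tau .\tag{7.3}$$
We have $a_j\lesssim\tilde a_j$ and $E_0\lesssim A\delta$. Proposition 4.1 gives $E_n\lesssim_A\delta\,\bar\tau^{C_A\delta}$.

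Since $\xi$ is a smooth function of the first moments of $\beta$, the quantity $|w,b|_{n-3}$ obeys the same bound. Interpolate with $d_j$ on each slab, and sum by Hölder's inequality. As $n\gg k_2/\mu$,
$$\|w,b\|_{k_2,\theta-\mu}\lesssim_A\delta .\tag{7.4}$$

**Step 2: Rotations.** For $r\ge R_0+4$, equation (3.2) becomes
$$\Box\varphi=Q+W,\qquad Q=H(\partial\varphi)\partial^2\varphi,\qquad W=W_2\partial^2\varphi+W_1\partial\varphi+W_0 .$$
The coefficients $W_1,W_2$ are smooth functions of $(\partial\varphi,\tau,y)$, whose $\Gamma$-derivatives are $O(|V|r^{-3})$. Here it matters that $\xi$ is evaluated at $\tau$, which the rotations annihilate.

The term $W_0$ is supported in $u\ge1$, and comes from $b$, $\dot b$ and the cutoff $\zeta(u)$. For the latter we use
$$[\Box,\zeta(u)]=2\zeta'(u)(\partial_++r^{-1}).$$
Thus $S:=-[\Box,\zeta(u)]\phi_{V,\xi(\tau)}$ is supported in $1\le u\le2$ and is $O(|V|r^{-3})$. With (7.4),
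$$|\Gamma^{\le n'}W_0|\lesssim|V|\,r^{-3}\big(\mathbf 1_{1\le u\le2}+\bar\tau^{-0.94}\big).$$

Apply Lemma 6.3 to $\chi_2\Gamma^I\varphi$ for $|I|\le n'$, with $k=H(\partial\varphi)+W_2$. The right side has three kinds of terms.

- Products of at least two factors $\Gamma^J\partial\varphi$, of total order at most $n'+1$, with no factor above order $n'$. On the cells $[\tau-1,\tau]\times[r,r+1]\times S^2$, the $\Gamma$-norms are ordinary Sobolev norms. The Gagliardo–Nirenberg inequality on each cell bounds these products in $L^2$ by $\tilde a_j\|\Gamma^{\le n'}\partial\varphi\|_{L^2}$. The terms from $H$ in $|\partial k|+|k|/r$ are also bounded by $\tilde a_j$.
- Terms $O(|V|r^{-3})\Gamma^{\le n'}\partial\varphi$. Where $\chi_2=1$, these are absorbed by the space-time integral on the left.
- $\Gamma^IW_0$, and terms supported in $r\le R_0+5$. These are $O_A(\delta)$ in $r^{-3/4}L^2_{\tau,y}$ by (7.4). For undifferentiated $\varphi$ we use $|\varphi|\le\int|\partial_r\varphi|\,dr\lesssim D_2\bar\tau^{-0.9}\log\bar\tau$.

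By (7.3) and Gronwall's inequality, $\|\Gamma^{\le n'}\partial\varphi\|_{L^2}\lesssim_A\delta\bar\tau^{C_A\delta}$. The Sobolev inequality on cells, followed by interpolation with $D_2$, gives
$$|\Gamma^{\le n'-3}\partial\varphi|\lesssim_A\delta\,r^{-1}\bar\tau^{C_A\delta},\qquad|\Gamma^{\le k_1}\partial\varphi|\lesssim_A\delta\,r^{-1}\bar\tau^{\mu}u^{-0.9}.\tag{7.5}$$

**Step 3: The quadratic term.** Let $r\ge\bar\tau/2$ and $|I|\le k_1-4$. Integrating (7.5) along incoming rays from $u=1$ gives $|\Gamma^{\le k_1}\varphi|\lesssim_A\delta\bar\tau^{-1+\mu}u^{0.1}$. Next integrate
$$\partial_-\partial_+(r\Gamma^I\varphi)=r\,\Gamma^I(Q+W)+r^{-1}\Delta_S\Gamma^I\varphi$$
along the same rays. For bounded $\tau$ no integration is needed. We obtain
$$|\partial_+\Gamma^I\varphi|+|\nabla_{\rm ang}\Gamma^I\varphi|\lesssim_A\delta\,\bar\tau^{-2+2\mu}u^{0.1}.$$
In the region $r\le\bar\tau/2$ we have $u\simeq\bar\tau$. Hence, for $|I|\le k_1-8$ and all $r\ge R_0+4$,
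$$|\Gamma^IQ|\lesssim_A\delta^2r^{-2}\bar\tau^{2\mu}u^{-1.8},\qquad|\partial_+\Gamma^IQ|\lesssim_A\delta^2r^{-2+3\mu}\bar\tau^{-1}u^{-0.7}.\tag{7.6}$$
If $\Lambda=0$, each quadratic term in $\Gamma^IQ$ contains a derivative $\partial_+$ or $\nabla_{\rm ang}$, by the null condition. In that case
$$|\Gamma^IQ|\lesssim_A\delta^2\bar\tau^{-3+3\mu}u^{-0.8}\qquad(r\ge\bar\tau/2).\tag{7.7}$$

**Step 4: Momentum and the bound on $V$.** Expand $\mathcal N(q)=0$ about $q_{V,\xi(\tau)}$. In $u\le3$, use instead that $\phi=0$, so that $\varphi$ is explicit. This gives
$$\mathcal L^{\xi(\tau)}(w,b)=(\chi_2Q+S,0,0)+\tilde f,$$
$$|\partial^I\tilde f|\lesssim r^{-3}\mathbf m^2+\mathbf 1_{u\le3}\,|V|r^{-3}\sum_{i\le|I|+1}|\partial_\tau^ib|+\mathbf 1_{1\le u\le3}\,|V|^2r^{-4}.\tag{7.8}$$
Here $\mathbf m$ is the sum of the absolute values of the derivatives of $\partial\varphi$ and $b$, and of the supremum norms of those of $\gamma$, up to order $|I|+2$.

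By (3.7), the time derivative of $\mathcal P^{\xi(\tau)}$ is $\langle\mathcal L^\xi(w,b),Z\rangle+b\cdot\partial_\xi\mathcal P^\xi$. The weight $r^{-3}$ in $Z$ and (5.1) give
$$\Big|\frac d{d\tau}\mathcal P^{\xi(\tau)}\Big|\lesssim|w,b|_5^2+|V|^2\bar\tau^{-3}.$$
Integrating backward from (7.1),
$$|\mathcal P^{\xi(\tau)}(\tau)|\lesssim_A\delta^2\bar\tau^{-1.9}.\tag{7.9}$$
At $\tau=0$, (2.1) gives
$$\mathcal P^{\xi(0)}=-\int_{S^2}\Phi^{\rm in}\omega-\frac{2\pi}3V+O_A(\delta^2).$$
This proves (2.2) and $|V|\lesssim\delta$.

**Step 5: The bound on $D_1$.** Let $\varphi_0=\Box^{-1}\big(\zeta(\tau)(\chi_2Q+S)\big)$. Apply Lemma 6.2(ii) and (7.6) to the first term, and Lemma 6.1(ii) to the second. We get
$$|\partial^{\le k'+3}\partial\varphi_0|\lesssim(|V|+C_A\delta^2)\,\bar\tau^{-0.98}u^{-0.6}.$$
The $L^2_y$ norm of $r^{-\varsigma}\bar\tau^{-0.98}u^{-0.6}$ is $O(\bar\tau^{-1.47})$, and $1.47-\theta>\frac12$. Hence
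$$\|(\varphi_0,0),0\|_{k'+3,\theta}\lesssim\delta .\tag{7.10}$$

Apply Theorem 5.1 to $\big(\zeta(\tau)w-(\varphi_0,0),\ \zeta(\tau)b\big)$. The term $\chi_2Q+S$ cancels from the source. What remains is the following.

- Commutators with $\zeta(\tau)$, which are $O(\delta)$.
- Derivatives of $\varphi_0$, on the boundary or with coefficients $O(r^{-3})$. These are $O(\delta)$ by (7.10) and (5.1).
- The term $(\mathcal L-\mathcal L^\xi)(w,b)$, whose coefficients are $O(|\xi|r^{-3})$. It is $O_A(\delta^2)$ by (7.2) and (7.4).
- The term $\tilde f$, which is $O_A(\delta^2)$ by (7.4). For the first part of (7.8) we use $\sup\mathbf m\lesssim_A\delta\bar\tau^{-0.8}$. For the second we use $\|r^{\varsigma-3}\|_{L^2(u\le3)}\lesssim\bar\tau^{-0.01}$. Both gains exceed the loss $\bar\tau^\mu$ in (7.4). The third part contributes $|V|^2\|\bar\tau^{-0.56}\|_{L^2}$.

The momentum is $O(\delta)$ in the weighted norm, by (7.9), (7.10) and $|\mathcal P-\mathcal P^\xi|\lesssim|\xi|\,|w,b|_1$. Therefore $D_1\lesssim\delta$.

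**Step 6: The bound on $D_2$.** For $r\le R_0+5$ it follows from Step 5, and for $\tau\le2$ from the local theory. Let $|I|\le3$. We estimate the three parts of
$$\Box\big(\zeta(\tau)\chi_2\Gamma^I\partial\varphi\big)=[\Box,\zeta\chi_2]\Gamma^I\partial\varphi+\zeta\chi_2\Gamma^I\partial W+\zeta\chi_2\Gamma^I\partial Q .$$

The commutator is supported in a bounded range of $r$, and is $O(\delta\bar\tau^{-\theta})$ by Step 5.

For the second part we need $|\Gamma^{\le5}\partial\varphi|\lesssim_A\delta u^{-0.903}$. For $r\le\bar\tau^{1/250}$ this follows from the bound $r^{5+\varsigma}\bar\tau^{-\theta}D_1$, and for larger $r$ from (7.5). Hence $|\Gamma^{\le4}W|\lesssim|V|r^{-3}u^{-0.903}$. By Lemma 6.1(i), the first two parts contribute $O(\delta r^{-1}u^{-0.9})$.

The third part is a sum of terms $\partial(\zeta\chi_2\Gamma^JQ)$ with $|J|\le3$, plus terms of size $C_A\delta^2\bar\tau^{-1.7}$ supported in a bounded range of $r$. By Lemma 6.2(i) and (7.6), it remains to bound $\int r'|\Gamma^JQ|\,dr'$ along outgoing rays.

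If $\Lambda=0$, this integral is $O_A(\delta^2u^{-1})$, by (7.6) for $r'\le u$ and (7.7) for $r'\ge u$.

If $\Lambda\ne0$, bound one factor by $D_2$ and the others by the first estimate in (7.5). The integral is then at most
$$C_A\delta^2u^{-0.9}\,T^{C_A\delta}\log T .$$
This is at most $\delta u^{-0.9}$ when $T\le2e^{c/\delta}$ and $c=c(A)$ is small. It is the only place where $T$ is restricted. Hence $D_2\lesssim\delta$. ∎

### 7.2. Continuation

Fix $A$ large compared with $C_0$. We first show that (7.1) can be maintained as $T$ varies.

Since $\beta_V$ is even, the condition $\xi(T)=0$ says that $x_0+VT$ is the point about which the radial graph of $\partial B(T)$ has zero first moments. This point does not depend on $V$. With $x_0$ so determined, the $V$-derivative of $\mathcal P(T)$ is
$$-\frac{2\pi}3I+O_A(\delta).$$
The main term comes from differentiating $\phi_{V,0}$. Differentiating the coefficients contributes $O_A(\delta)$. Varying $V$ also tilts the slice $\tau=T$, moving its points by $O(r)$. This contributes at most
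$$C\int r^{-3}\cdot r\,|\partial^2\phi|\,dy\lesssim\|\partial^2\phi\|_{L^2}\lesssim_A\delta .$$
So (7.1) can be solved by the implicit function theorem, continuously in $T$. For $T=3$ it has a solution with $|V|+D_1+D_2\lesssim\delta$, by Proposition A.1.

For an admissible triple, (7.4) and (7.5) show that the state on $\tau=T$ is $O_A(\delta)$ in $C^{k_0}$. Near the bubble this slice is $t=T$, and elsewhere it is spacelike. Proposition A.1 and the usual local theory for the Cauchy problem extend the solution by a fixed amount in $\tau$.

The norms $D_1,D_2$ depend continuously on $(T,V,x_0)$. Therefore the set of $T$ belonging to an admissible triple is closed, by compactness in $(V,x_0)$. By Proposition 7.1 it is open to the right, up to $2e^{c/\delta}$ when $\Lambda\ne0$.

If $\Lambda\ne0$, take $T=2e^{c/\delta}$, which covers the support of the solution for $t\le e^{c/\delta}$. If $\Lambda=0$, let $T\to\infty$ along a sequence for which $(V,x_0)$ converges. The bounds pass to the limit.

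Put $X(t)=x_0+Vt+\xi(t)$. The estimates for $\tilde\beta$ and $X$ follow from the bound on $D_1$ and (7.2). In $u\ge3$ we have $\langle t\rangle\simeq\bar\tau$, $\langle t-|x|\rangle\simeq u$ and $|\xi(t)-\xi(\tau)|\lesssim\delta r\bar\tau^{-\theta}$. So the estimate for $\Phi$ there follows from the bound on $D_2$. In $u\le3$ it follows from $\Phi=0$ and the decay of $\Phi_V$. This proves Theorem 2.2. ∎

## 8. Steepening of the radiated wave; Proof of Theorem 2.3

For a radial flow with velocity $U$ and sound speed $c_s=\sqrt{p'(\rho)}$, put $z_\pm=U\pm\int_1^\rho c_s\,d\rho/\rho$. Here $r=|x|$. The Euler equations become
$$\big(\partial_t+(U\pm c_s)\partial_r\big)(rz_\pm)=Uz_\pm\mp c_sz_\mp,\qquad U+c_s=1+\tfrac\Lambda2z_++O(|z_-|+z_+^2).\tag{8.1}$$

Fix a large $R$ and take $\beta^{\rm in}=0$. Take radial data with $z_-=0$, and with $rz_+$ equal to $\delta\operatorname{sgn}\Lambda$ times a bump function. The bump is supported in $|r-R|\le1$ and attains its maximum $1$ at $R$. The liquid near the bubble is at rest, so the data are compatible.

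Suppose a smooth solution exists. Let $r=r_*(t)$ be the outgoing characteristic from $r=R$. The line $r=t+R+1$ is also an outgoing characteristic, and the liquid beyond it is at rest. The interface moves with the liquid, so it cannot overtake $r_*$. By uniqueness in domains of determinacy, the solution is radial for $r\ge r_*$.

In the strip $r_*(t)\le r\le t+R+1$ assume that
$$|rz_+|\le2\delta,\qquad|rz_-|\le4\delta/r,\qquad r_*(t)\ge t+R-\tfrac12 .$$
Incoming characteristics cross the strip in time less than one. So (8.1) gives $|rz_-|\le3\delta/r$. Along outgoing characteristics the derivative of $rz_+$ is $O(\delta r^{-2})$, so $rz_+$ changes by $O(\delta/R)$. For large $R$ it follows that
$$\dot r_*\ge1+\frac{|\Lambda|\delta}{4r_*}.$$
All three assumptions are improved, so they hold as long as the solution is smooth.

Since $r_*\le t+R+1$, we obtain
$$r_*(t)-t-R\ge\frac{|\Lambda|\delta}4\log\frac{t+R+1}{R+1}.$$
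The two characteristics therefore meet by the time $(R+1)e^{4/(|\Lambda|\delta)}$. This is impossible for a smooth flow. ∎

## Appendix A. Local solvability

**Proposition A.1.** *There are $k_0$ and $\epsilon_0$ such that smooth compatible data, with $(\beta,\nabla_{t,x}\Phi)$ of $C^{k_0}$ norm at most $\epsilon_0$, generate a unique smooth solution for $0\le t\le5$. For each $k$ there is $k''$ such that, if the $C^{k''}$ norm of the data is sufficiently small, it bounds the $C^k$ norm of the solution up to a constant.*

*Proof.* By finite propagation speed and the usual Cauchy theory away from the bubble, we may cut off the data and replace $\mathbb R^3$ by a large torus. Take $V=x_0=0$.

We use the Nash–Moser theorem in the following form [5, Theorem III.1.1.1]. If a smooth tame map between tame Fréchet spaces has an invertible derivative throughout an open set, and the inverses form a smooth tame family, then the map is locally invertible with smooth tame inverse.

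**Linearization away from solutions.** Replace $\mathcal N_2$ by
$$R^2(p-P_B+\sigma\kappa)-(\partial_R\Phi)\,\mathcal N_1 .$$
This does not change the solutions. Away from solutions, the material derivative at $r=1$ has a radial component $J^r/J^0$. It contributes $\mathcal N_1\partial_r\psi$ to the variation of $R^2p$, and the variation of $\partial_R\Phi$ cancels this term.

By (3.4), the linearized equations at any small $q$ are then equivalent to
$$Lw+(c_0\eta,\ c_1\eta,\ 0)=f,\tag{A.1}$$
with smooth coefficients $c_0,c_1$ and with $\mathcal S$ changed by a multiplication operator. Let $f$ be smooth and vanish to infinite order at $t=0$.

**Existence for (A.1).** Add $\epsilon\,\partial_t^2\eta$ to the third equation. By (3.5), we obtain a second order variational evolution equation on $H^1\times H^1(S^2)$. Its mass form is positive, and its first order part is antisymmetric up to lower order terms. Galerkin's method gives a solution which is smooth in time.

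For estimates uniform in $\epsilon$ use (4.1), with $\frac\epsilon2\|\partial_t\eta\|_S^2$ added to $\mathcal E$. The terms are treated as follows.

- Boundary sources are integrated by parts in time.
- In $\int c_1\eta\,\partial_t\psi$, substitute for $\partial_t\psi$ from the third equation. The part containing $\epsilon\,\partial_t^2\eta$ is integrated by parts in time.
- The energy controls $\|w\|^2$ apart from the first moments of $\eta$. These are recovered by testing with $(\chi_0\omega_j,0)$, which bounds the time derivative of $\int_{S^2}\eta\,\omega_j-\int\chi_0\omega_j\,g^{0\nu}\partial_\nu\psi$ by $\|w\|$ and the source.

Gronwall's inequality bounds $\|w\|$.

Now differentiate the weak form $k$ times in $t$. Each commutator is of one of two kinds. It is either an interior term bounded in $L^2$, or a functional on $H^1\times H^1(S^2)$ whose time derivative is bounded. In both cases the bound is a sum of terms $C\|q\|_{C^{j+4}}\|\partial_t^{k-j}w\|$ with $j\ge0$, up to bounded factors and the $L^2$ norms of $\partial_t^i\psi$, $i \le k$. The second kind is integrated by parts in time. So the same estimate applies.

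Let $\epsilon\to0$, and recover spatial derivatives from the elliptic estimates for the Neumann problem and for $\mathcal S$. Induction and interpolation give a unique solution vanishing to infinite order at $t=0$, with
$$\|w\|_{H^k}\le C_k\big(\|f\|_{H^{k+d}}+\|q\|_{H^{k+d}}\|f\|_{H^d}\big)$$
for a fixed $d$, in space-time norms. The same construction solves the stationary problem of Section 5 on every finite time interval.

**The nonlinear problem.** By compatibility and Borel's lemma, there is a smooth $q_a$ with the given data such that $\mathcal N(q_a)$ vanishes to infinite order at $t=0$. Any fixed number of its derivatives can be bounded by a norm of the data. Apply the Nash–Moser theorem at the origin to
$$(q_a,w)\mapsto\big(q_a,\ \mathcal N(q_a+w)-\mathcal N(q_a)\big),$$
where $w$ vanishes to infinite order at $t=0$. The preimage of $(q_a,-\mathcal N(q_a))$ gives the solution. The tame bounds on the derivative of the inverse give the stated estimate.

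**Uniqueness.** The difference $w$ of two smooth solutions vanishes to infinite order at $t=0$, and solves (A.1) with a source quadratic in $w$. On a time interval $[0,t]$, the energy estimate bounds $\sup\|w\|$ by $C\|w\|_{H^d}^2$. By interpolation and smoothness,
$$\|w\|_{H^d}^2\lesssim\|w\|_{L^2}\|w\|_{H^{2d}}\lesssim t^{1/2}\sup\|w\| .$$
Hence $w=0$ for small $t$, and the argument can be repeated. ∎
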